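# Insertion Methods for the Traveling Salesman Problem Are Sublogarithmic

Claude

*Autonomous unpublished manuscript*

**Abstract.** An insertion method builds a traveling salesman tour by taking the points in some order and placing each one where it adds the least length. Rosenkrantz, Stearns and Lewis showed in 1977 that, on $n$ points of a metric space, any such tour is at most $\lceil\log_2 n\rceil+1$ times the optimum. It has remained open whether a ratio of order $\log n$ can occur. We prove that it cannot: the ratio is $o(\log n)$, uniformly over metrics, insertion orders and ways of breaking ties. In particular, this improves the bound for farthest insertion and random insertion. The proof shows that a logarithmic ratio would force almost all of the cost into a rigid pattern, in which the tour grows no faster than the optimal tour does under refinement.

**Key words:** *Approximation ratio; Farthest insertion; Greedy algorithm; Quantitative rectifiability; Traveling salesman problem.*

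## 1. Introduction

Greedy constructions are among the oldest tools for the traveling salesman problem, and insertion methods are among the most widely used. They maintain a tour of the points seen so far and differ only in the choice of the next point. Here we study their worst-case ratio to the optimal tour in general metric spaces.

Rosenkrantz, Stearns and Lewis (1977) proved that nearest insertion and cheapest insertion have ratio at most 2. For an arbitrary order they proved the bound $\lceil\log_2n\rceil+1$, and left open whether logarithmic growth is possible. Bafna, Kalyanasundaram and Pruhs (1994) and Azar (1994) constructed orders with ratio $\Omega(\log n/\log\log n)$, already in the plane. Azar (1994) also showed that the ratio of random insertion is unbounded, and Hurkens (1992) gave constant lower bounds for farthest insertion. To our knowledge, $O(\log n)$ has remained the best upper bound in general metrics, even for these two rules. Azar, Panigrahi and Vardi (2026) discuss the problem from the online point of view.

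For several related methods the logarithm is the right answer. This is so for the nearest neighbor rule (Rosenkrantz et al., 1977), the greedy edge and savings methods (Brecklinghaus and Hougardy, 2015), and the greedy online Steiner tree (Imase and Waxman, 1991). The known bound for insertion uses only that a point costs at most twice its distance to the earlier points. The Steiner tree examples show that this fact alone can give nothing better.

We show that insertion methods have ratio $o(\log n)$. The proof uses the full greedy condition, that a new point costs no more in its chosen edge than in any other edge. We combine it with the principle that a short curve is nearly straight at most places and scales. That principle goes back to Jones (1990). Its metric form, in terms of excess in the triangle inequality, was developed by Hahlomaa (2005), Schul (2007), and David and Schul (2021). We prove the version that we need.

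Section 2 describes the methods and fixes notation. Section 3 states the results, and Section 4 lists what remains open. All proofs are in Section 5.

## 2. Insertion Methods

Consider a metric space with $n$ points and distance $d$, scaled so that the optimal tour has length 1. Put $L=\log_2n$. For an edge $e=ab$ write
$$|e|=d(a,b),\qquad X_e(z)=d(a,z)+d(z,b)-d(a,b).$$

**Insertion algorithm:**

(i) Start with the tour on any two points, which has two edges.

(ii) Choose any point $x$ not on the tour, and any tour edge $e=ab$ minimizing $X_e(x)$. Replace $e$ by its *children* $ax$ and $xb$.

(iii) Repeat (ii) until all points are on the tour.

Let $T$ be the final length, and let $R(n)$ be the supremum of $T$ over all spaces and all choices.

The edges ever created form a binary forest. We call an edge a *split* if it is replaced, and *final* otherwise. A split $e$ has children $e_1,e_2$, a point $x=x(e)$, and a cost $c=c(e)=c(x)=X_e(x)$. If $y$ is inserted into a tour containing $f=ab$, then
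$$c(y)\le X_f(y)\le 2d(y,a).\tag{1}$$
The triangle inequality also gives
$$X_e(z)\le c(e)+X_{e_i}(z),\qquad i=1,2.\tag{2}$$

Splits with $c<1/n$ cost at most 1 in total. Every other split has a *level* $\delta$, the power of two with $\delta\le c<2\delta$. By (1), the points of one level are $\delta/2$-separated. Hence each level costs at most 4, and $T\le4L+O(1)$. This is the classical argument.

We embed the space isometrically in $\ell_\infty^n$ and draw the optimal tour as a closed polygon $\Gamma$, with arc length measure $\mu$ counted with multiplicity. The *excess* of a path is its length minus the distance between its ends. Passing to a subpath does not increase the excess. The *lens* of a pair $a,b$ is
$$\Lambda(ab)=\{z: d(z,a)<d(a,b),\ d(z,b)<d(a,b)\},$$
and the *density* of an edge is $\varrho(e)=\mu(\Lambda(e))/|e|$. The letter $C$ denotes absolute constants.

## 3. Theoretical Properties

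Our main result answers the question of Rosenkrantz, Stearns and Lewis.

**Theorem 1.** *$R(n)/\log n\to0$ as $n\to\infty$.*

**Remark 1.** The order may be chosen adaptively by an adversary. Thus the theorem covers farthest insertion, every outcome of random insertion, and the greedy rule for maintaining a tour online.

**Remark 2.** The proof is by contradiction and gives no explicit rate.

Suppose from now on that $T\ge\kappa L$ along a sequence of instances with $n\to\infty$, where $\kappa>0$ is fixed. Choose a split $e$ at random, with probability proportional to its cost. The symbols $O_p$ and $o_p$ refer to this choice. We write $A\asymp_pB$ if $A=O_p(B)$ and $B=O_p(A)$, and "whp" for "with probability tending to one". Two elementary rules will be used often.

* **(R1)** If nonnegative numbers $\xi(e)$ sum to $o(L)$, then $\xi(e)=o_p(c(e))$.
* **(R2)** If $e\mapsto e'$ is injective, is defined whp, and has $c(e)=O_p(c(e'))$, then whatever holds whp for $e$ holds whp for $e'$.

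A *coordinate of tolerance $\tau$* on a set is a real function $\pi$ with
$$\big||\pi(y)-\pi(z)|-d(y,z)\big|\le\tau\quad\text{for all }y,z.$$
An edge $f$ *straddles* $y$ if $\pi(y)$ lies between the values at its ends. Then $X_f(y)\le3\tau$.

If $o$ is an end of a diameter of the set, then $\pi$, after a shift and a reflection, is within $5\tau$ of $d(o,\cdot)$. So any two coordinates agree up to five times the sum of their tolerances. Also, a compact set with no coordinate of tolerance $11\tau$ contains four points with none of tolerance $\tau$.

Call $x$ *$(\sigma,\tau)$-linear* if $\Gamma\cap B(x,\sigma)$ has a coordinate of tolerance $\tau$, normalized by $\pi(x)=0$. Call it *$(\sigma,\tau)$-straight* if, in addition, an arc of $\Gamma$ in this ball runs from $\{\pi\le-\sigma+\tau\}$ to $\{\pi\ge\sigma-\tau\}$. We call this the *crossing arc*. The next result describes the surroundings of a random split.

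**Theorem 2.**

*(a) Let $L^{0.7}\le\alpha\le L^{1.1}$ and $L^{-0.1}\le\beta\le L^{0.1}$. The splits whose points are not $(\alpha\delta,\beta\delta)$-straight cost at most $C(\alpha/\beta+L^{0.7})$.*

*(b) There is a class of tame splits, containing $e$ whp, such that the tame splits of level $\delta$ with points in any ball of radius $r\in[\delta L^{0.7},\delta L^{1.15}]$ cost at most $Cr$.*

*(c) $|e_i|\asymp_pcL$ for $i=1,2$.*

*(d) Fix $\rho>0$. With probability at least $1-C\rho/\kappa-o(1)$, the point $x$ lies in no lens $\Lambda(ab)$ for which $a,b$ are joined by a path of length at most $\rho\delta L$ whose edges were all created before $x$ was inserted.*

We next describe the descendants of a random split. Put $K_0=\lceil\log\log L\rceil$. A split is *$K$-regular* if it has a level $\delta$ and both children have lengths in $[\delta L/K,K\delta L]$. It is *minor* if it is not $K_0$-regular.

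Start at a child $e_i$ of a non-minor split, and pass to the longer child for as long as the current edge is a minor split. This sequence is the *run* of $e_i$. If it ends at a split, that split is the *successor* $e_i^*$. The shorter children left behind form two paths, the *tails* of the run, one at each end of $e_i^*$.

Generation 0 of $e$ is $\{e\}$, and generation $j+1$ consists of the successors of generation $j$. Its members are naturally ordered, and all but the first and last are called *inner*. The *chain* on side $i$ of $x$ starts at $e^{(1)}=e_i^*$, and $e^{(j+1)}$ is the successor of $e^{(j)}$ nearer to $x$. Let $W_j$ be the tail nearer to $x$ of the run ending at $e^{(j)}$. Thus $W_1,W_2,\dots$ form a path starting at $x$. Finally, put
$$\theta(e)=\frac{c(e)}{\max(|e_1|,|e_2|)},\qquad w(e)=\theta(e)|e|.$$
We always have $w\le2c$, and $w\ge c$ for non-minor splits.

**Theorem 3.**

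*(a) Whp both successors exist. The minor splits on their runs cost $o_p(c)$, and*
$$|e_i^*|=(1+o_p(1))|e_i|,\qquad\theta(e_i^*)=(1+o_p(1))\theta(e).$$

*(b) The largest length in generation $j$, divided by $|e|$, tends to zero in probability as $n\to\infty$ and then $j\to\infty$. If $G$ contains $e$ whp, then in the same limit $e$ is, with probability tending to one, an inner member of generation $j$ of a split in $G$.*

*(c) For fixed $j$, the tail $W_j$ has length $O_p(c)$ and points forward. That is, a coordinate of tolerance $\tau$ on $\Gamma\cap B(x,\delta L^{3/4})$, oriented towards the far end of $e_i$, increases along $W_j$ by at least $|W_j|-C\tau-o_p(c)$.*

**Remark 3.** By (R2), part (a) can be iterated any fixed number of times. Each generation has total length $(1+o_p(1))|e|$, and its cost lies between $(1/2-o_p(1))w(e)$ and $(1+o_p(1))w(e)$.

**Remark 4.** Part (c) says that the descendants of an edge do not fold back over each other. We can then give them disjoint pieces of $\Gamma$, which limits the factor by which the edge can grow.

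## 4. Conclusions and Future Studies

No insertion method attains the logarithmic bound of 1977. With the known lower bound, $R(n)$ is $\Omega(\log n/\log\log n)$ and $o(\log n)$. We have not determined its exact order. An explicit upper bound by our method would need a quantitative form of Theorem 3. For farthest insertion the points arrive in order of scale, which may make such a form easier to obtain.

## 5. Technical proofs

Theorem 1 is deduced from Theorems 2 and 3. The proof of Theorem 3 uses Theorem 2, and the proof of Theorem 2 uses neither of the others.

For an edge $g=ab$ and an interval $J=(s,t)\subset(0,|g|)$, define
$$\Lambda(J)=\{z:d(z,a)<t,\ d(z,b)<|g|-s\}.$$
The *deficit* of $J$ is $|g|-|J|$.

**Proof of Theorem 1.** We derive a contradiction from $T\ge\kappa L$, using Lemmas 1 and 2 below. Fix a small $\eta>0$.

*Step 1: blocks.* The *block* with *top* $e=pq$ consists of generations $0,\dots,k-1$ of $e$ and the minor splits on their runs. Let $E$ be its cost. It turns $e$ into a path. Let $x_1,\dots,x_{N-1}$, where $N=2^k$, be the points of its non-minor splits in order along this path. Put $x_0=p$ and $x_N=q$. Let $E_i$ be the excess of the subpath $P_i$ from $x_{i-1}$ to $x_{i+1}$.

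For a large fixed $k$ and all large $n$, we claim that there are disjoint blocks with the following properties.

* **(B1)** The splits outside the blocks cost at most $\eta L$.
* **(B2)** For each top, $x(e)$ is $(\sigma,\tau)$-straight with $\sigma\ge3|e|$ and $\tau\le\eta E$. Also $E\le|e|L^{-0.9}$, and each section between consecutive $x_i$ has length in $[|e|L^{-0.1},|e|/10]$.
* **(B3)** $\sum_{\rm blocks}\sum_iE_i\le\eta L$.
* **(B4)** $\sum_{\rm blocks}E\,(\varrho(e)-1)_+\le CL$.

Whp $E\ge kc(e)/3$. So, by Theorems 2 and 3, (B2) holds with probability as close to one as we wish when $k$ is large. Call $e$ eligible if (B2) holds and the whp statements used below hold throughout its block. Go down the forest, and select the block of each eligible split that is not in a block already selected. This gives (B1) and (B2). Lemma 2 gives (B4), since every non-minor split of the block has density at least $\varrho(e)-1$.

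For (B3), fix $\eta'>0$ and let $y$ be the oldest of $x_{i-1},x_i,x_{i+1}$. Each $y$ arises from at most three indices. If $y\ne p,q$, then $P_i$ is a subpath of the path produced by the split of $y$, its two chains within the block, and the associated runs. So $E_i$ is at most the cost of these splits. If $y$ is $p$ or $q$, use instead the line of outermost successors of $e$ at $y$.

Minor splits cost $o(L)$ in total. By Theorem 3(b), we can choose $j$ so that the splits more than $j$ steps down these lines cost at most $\eta'L$. The remaining ones contribute at most $Cjc(y)$, or $Cjc(e)$ when $y\in\{p,q\}$. The latter terms sum to at most $CjL/k$.

Call $y$, of level $\delta$, *calm* if it is $(\zeta\delta L,\eta'\delta)$-straight, lies at least $j'$ generations above the bottom of its block, and has all lengths in its generation $j'$ below $\zeta\delta L/10$. Choose $\zeta$ small, then $j'$ large, then $k$ large. The points that are not calm then cost at most $\eta'L/j$.

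If $y$ is calm, $P_i$ lies in its straight ball. It consists of two members of generation $k$, in the correct order, and four strings of tails, which point forward by Theorem 3(c). Hence $E_i\le C\eta'c(y)$. The total is at most $C\eta'L$, which gives (B3).

*Step 2: marking.* A *stage* consists of a block and the splits below it that are not in or below another such block. It turns the top into a path whose edges are final or are tops.

Fix $F\ge2$ and process the stages downwards. An edge is either *free* or *marked* with an interval. Initially all edges are free. On reaching a top $e$, do the following.

1. If $e$ is marked with deficit above $|e|/2$, *release* it, making it free.
2. If $e$ is now free and $\varrho(e)\le F$, mark it with its full interval and call it a *source*.
3. If $e$ is marked, mark the edges produced by its stage as in Lemma 1. Otherwise leave them free.

Let $A$ be the total length of the sources and $D$ the total increase of deficit over all stages. Let $H(F)$ be the cost of the blocks whose tops have density above $F$. Released edges have total length at most $2D$. Balancing the free length gives
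$$A+(\text{length of the free final edges})\le1+\eta L+H(F)+2D.$$

Apply (4) in each stage to the final edges that it produces. Among the stages belonging to one source, the sets on the right of (4) are disjoint and lie in the lens of the source. So the marked final edges have total length at most $2FA+D$. Therefore
$$T\le2F\big(1+\eta L+H(F)+3D\big).\tag{3}$$

*Step 3: the deficit.* Write $\Delta$ for the deficit of a marked top and $E'$ for the cost of its stage outside the block. By Lemma 1 and (B1)–(B3), the stages with $E'>E$ or $\Delta\le|e|/\sqrt L$ contribute at most $C\eta L$ to $D$. Call the other marked stages *worn*.

Give an edge $g$ with deficit $\Delta_g$ the potential
$$\Phi(g)=\min\big\{\sqrt{\Delta_g|g|},\ L^{1/4}\Delta_g\big\}.$$
This function is concave and homogeneous, and it vanishes at sources. So a stage raises the total potential by at most $CL^{1/4}(E+E')$.

In a worn stage, all but $CE$ of the deficit lies on edges of total length at most $0.8|e|$, and $E=o(\Delta)$. The edges produced therefore have total potential at most $0.9\,\Phi(e)+CL^{1/4}E$. Summing gives $\sum_{\rm worn}\Phi(e)\le CL^{5/4}$. For a worn stage, $\Phi(e)\ge L^{-1/4}|e|\ge L^{0.65}E$. Thus these stages contribute $O(L^{0.6})$, and $D\le C\eta L$.

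*Step 4: choice of $F$.* By (B4), $\sum_{i=1}^M2^iH(2^i)\le CL$. So some $F\le2^M$ has $FH(F)\le CL/M$, and (3) gives
$$T\le CL/M+C2^M\eta L.$$
Taking $M$ large and then $\eta$ small contradicts $T\ge\kappa L$. $\square$

**Lemma 1.** *Let a top $e$ satisfy (B2) and carry an interval $J$ of deficit $\Delta$. Let $P$ be obtained from the path of its block by further splits of total cost $E'$. The edges $g$ of $P$ can be given intervals $J_g$, with disjoint lenses contained in $\Lambda(J)$, such that for every set $\mathcal D$ of these edges*
$$\sum_{g\in\mathcal D}|J_g|\le2\mu\Big(\Lambda(J)\setminus\bigcup_{g\notin\mathcal D}\Lambda(J_g)\Big).\tag{4}$$
*Apart from an initial and a terminal part of $P$ of total length $\Delta$, the deficit is at most $C(E+E')$. If $\Delta\le|e|/\sqrt L$ and $E'\le E$, it is at most $C(\tau+E'+\sum_iE_i)$.*

**Proof.** We start with a construction for any path with initial point $o$ and excess $\xi$. Put $\varphi=d(o,\cdot)$. For each edge $g=ab$, taken in order, put $\xi_g=|g|-\varphi(b)+\varphi(a)$. These numbers are nonnegative and sum to $\xi$.

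Let $I_g=(s,\varphi(b))$, where $s$ is the largest value of $\varphi$ at the vertices up to $a$. These possibly empty intervals are disjoint, and their total length is at least the distance between the ends of the path. Set
$$J_g=\big(s-\varphi(a)+\xi_g,\ \varphi(b)-\varphi(a)\big).$$
The total deficit is at most $2\xi$, and $\varphi(\Lambda(J_g))\subset I_g$ by the triangle inequality. To $t\in J_g$ assign the *value* $\varphi(a)+t\in I_g$. It falls short of the position of $t$ along the path by between $0$ and $\xi$.

Let $J=(\alpha,\beta)$. For the general bound, apply the construction to $P$. Then remove from the intervals the first $\alpha+S$ and the last $|e|-\beta+S$ of $P$, where $S=E+E'+3\tau$. The remaining lenses lie in $\Lambda(J)$, and the remaining values lie in $(\alpha+3\tau,\beta)$.

Each such value equals $d(p,z)$ for some $z$ on the crossing arc, on the side of $p$ towards $q$. This $z$ lies in $\Lambda(J)$, since $X_e(z)\le3\tau$. It lies in the lens of no other edge. As $d(p,\cdot)$ is 1-Lipschitz, (4) follows.

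For the sharper bound, regard each $P_i$ as a subpath of $P$. This raises $\sum E_i$ by at most $2E'$. Apply the construction to each $P_i$, and intersect the at most two intervals that an edge receives. Trim the ends as before, now with $S=10\tau+E_1+E_{N-1}$. The deficit is as claimed.

The quantities $\Delta,E,E',\tau$ are all negligible compared with the length of a section. Hence edges in no common $P_i$ have lenses separated by the value of $d(p,\cdot)$. Likewise, the requirement $d(p,z)<\beta$ needs checking only in the last section. There it follows from
$$d(p,x_{N-1})+(\text{length of the last section})\le|e|+3\tau+E_{N-1}.$$
The other requirement is symmetric.

For a point of $J_g$, use its value in the $P_i$ whose center $x_i$ is nearest along $P$. Take $z$ on the crossing arc, beyond $x_{i-1}$, at that distance from $x_{i-1}$. Then $z$ avoids the other lenses of $P_i$ by construction. It avoids the remaining lenses because it is about half a section away from them.

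Also $z\in\Lambda(J)$. This is clear away from $p$ and $q$, and near them the choice of $S$ gives $\alpha+3\tau<d(p,z)<\beta$. Each $z$ is used for at most two indices $i$, which proves (4). $\square$

**Lemma 2.** *We have $\varrho(e_i^*)=\varrho(e)+o_p(1)$. There is a set $G$, containing $e$ whp, with $\sum_Gc(e)\varrho(e)\le CL$.*

**Proof.** By Theorem 2(b) and Fubini's theorem, the tame splits of one level satisfy
$$\sum c(e)\,\mu(B(x(e),r))\le Cr.\tag{5}$$
Hence $\varrho(e)=O_p(1)$, and a ball of radius $o_p(|e|)$ about $x$ has measure $o_p(|e|)$. The same holds at the ends of $e$. Indeed, the ends of an inner member of a generation are within $o_p(|e|)$ of points of earlier generations, so (R2) and Theorem 3(b) apply.

By straightness, the lenses of the successors partition $\Gamma\cap\Lambda(e)$ up to such balls. Thus $\varrho(e)$ is, up to $o_p(1)$, the average of the $\varrho(e_i^*)$ with weights $w(e_i^*)$.

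Consider the sum of $w(e)\exp(-\varrho(e))$ over all splits. Replacing each $e$ in a whp set by its two successors, and dropping the other terms, cannot increase this sum, because the successors are distinct. So the total gap in Jensen's inequality is $o(L)$. Strict convexity and tightness give the first claim.

Fix $\zeta>0$ and put $r=\zeta\delta L$. Suppose $|e_1|\ge r$. By Theorem 3(b), with probability as close to one as we wish, the members of a late generation whose lenses lie in $B(x,r)$ have total length at least $r/2$. They all have density $\varrho(e)+o_p(1)$, so whp
$$\varrho(e)\le1+3\mu(B(x,r))/r.$$
Let $\zeta\to0$ slowly and apply (5). $\square$

**Proof of Theorem 2.** We may always discard $O(\log L)$ levels. Write ${\rm St}(N)$ for the length of a shortest tree in $\ell_\infty^n$ containing $N$. It is monotone in $N$ and at most 1 for $N\subset\Gamma$. We use Lemma 3 below.

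*Part (b).* Let $1\le\alpha\le L^2$ and $1/L\le\beta\le\alpha$. Fix nested nets of $\Gamma$ at all dyadic spacings. At level $\delta$, let $N$ and $N'$ be those with spacing about $L^4\delta$ and $\delta/L^2$. Apply Lemma 3 with $\sigma=2\alpha\delta$ and $\tau=\beta\delta/5$.

If $x$ is not $(\alpha\delta,\beta\delta)$-linear, then the part of the tree in $B(x,\delta/5)$ is exceptional. These parts are disjoint and have length at least $\delta/6$. The increments $\Delta$ sum to $O(\log L)$ over the levels, and $\sigma|N|=O(L^{-2})$. So such points cost at most $C(\alpha/\beta)\log L$.

Call a split *tame* if its point is both $(L^{1.2}\delta,L^{0.6}\delta)$-linear and $(4L^{0.6}\delta,\delta/4)$-linear. The others cost $O(L^{0.7})$. Given a ball of radius $r$, use the first coordinate of one tame point to cut it into $O(r/(L^{0.6}\delta))$ pieces of diameter at most $2L^{0.6}\delta$. By the second kind of coordinate, each piece holds $O(L^{0.6})$ tame points of the level. This proves (b).

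*Part (a).* Put $\sigma=\alpha\delta$. At each level take a maximal $4\sigma$-separated set $S_\delta$ of tame points that are not $(\sigma,\beta\delta)$-linear. For each of them, take four points in its ball with no coordinate of tolerance $\beta\delta/11$.

Consider every $m$th level, for a large absolute constant $m$. Let $N$ consist of a base point and all points chosen at higher levels, and let $N'$ add those of the present level. Lemma 3, with radius $2\sigma$ and $\tau=\beta\delta/33$, gives
$$\sigma|S_\delta|\le C\sigma|N|+C(\alpha/\beta)\Delta.$$
On summing, the $\Delta$ telescope, and the terms $C\sigma|N|$ total at most $C+C2^{-m}\sum\sigma|S_\delta|$. Hence $\sum\sigma|S_\delta|\le C\alpha/\beta$. By (b), this bounds the cost.

Now let $x$ be linear but not straight. Follow $\Gamma$ from $x$ in both directions until the distance is $\sigma$. The two end points are within $3\beta\delta$ of each other, so with $x$ they form a triple of excess at least $\sigma$.

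Take a maximal $4\sigma$-separated set $S_\delta$ of such tame points. Add their triples, from high levels to low, to a polygon inscribed in $\Gamma$. A triple whose arc holds no earlier vertex adds at least $\sigma$ to the length. Using every $m$th level again, we get $\sum\sigma|S_\delta|\le C$. This proves (a).

*Upcrossings.* Call an edge a *$\lambda$-upcrossing* if it is longer than $\lambda$ and its parent is not. Let $U(\lambda)$ be their number. Then
$$\int U(\lambda)\,d\lambda=T_+:=\sum(|\text{child}|-|\text{parent}|)_+\le T.$$
So we can fix thresholds $\lambda_j\in[2^j,2^{j+1})$ with
$$\sum_j\lambda_jU(\lambda_j)\le2T_+.\tag{6}$$

Suppose $\Gamma\cap B(y,3\lambda)$ has a coordinate of tolerance below $c(y)/3$, where $\lambda\ge c(y)$. Suppose an edge of length at most $\lambda$, created before $y$ was inserted, straddles $y$. By (1), this edge was split before $y$ arrived. Either one child is a $\lambda$-upcrossing, or one child again has length at most $\lambda$ and straddles $y$. Thus a line of straddling edges leads to a $\lambda$-upcrossing. We call this the *descent argument*.

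*Part (c).* Let $s\le s'$ be the lengths of the children. Fix a large $K=2^{4m}$, and first consider tame splits with $s\le\delta L/K$. By (a), at a cost of $CLK^{-1/4}+o(L)$ we may assume that their points are $(\delta LK^{-1/4},\delta/100)$-straight.

Take a group of $m$ consecutive levels with highest level $\bar\delta$. Put $S=\bar\delta L/K$, and choose a threshold $\lambda\in[\sqrt KS/40,\sqrt KS/10]$. Cover $\Gamma$ by $O(1/S)$ balls of radius $S$. In each ball use the coordinate of a point of lowest level.

To each $x$ attach the open interval of length $c(x)/10$ that starts at $\pi(x)$ and points along its shorter child. The points whose intervals meet no later interval cost $O(S)$ per ball, hence $O(L/m)$ in all.

Suppose the interval of $x$ meets that of a later $y$. Since $|\pi(x)-\pi(y)|\ge0.49c(y)$ and $s\ge c(x)/2$, the shorter child at $x$ straddles $y$. Charge $x$ to the upcrossing $g$ given by the descent argument. Then $x$ is within $3S$ of the ends of the last ancestor of $g$ of length at most $S$. By (b), each $g$ is charged at most $CmS$. By (6), the total charge is at most $CmL/\sqrt K$. Letting $K\to\infty$ gives $cL=O_p(s)$.

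Next, put $h(t)=t\max\{0,\ln(2nt)\}$. This function is superadditive and $CL$-Lipschitz on $[0,2]$. Telescoping $h(|e|)-h(s)-h(s')$ gives
$$\sum_{c\ge1/n}s\ln(1+s'/s)\le CL^2.$$
So splits with $s\ge KcL$ cost at most $CL/K$. Those with $s\ge cL/K$ and $s'\ge K's$ cost at most $CKL/\ln K'$. This proves (c). A child can exceed its parent only if $s<c$, so we also get $T_+=o(L)$.

*Part (d).* By (a), we may assume that $x$ is $(100\rho\delta L,\delta/20)$-straight. Take a threshold $\lambda\in[\rho\delta L,4\rho\delta L]$. The points $a,b$ are at distance at least $\delta/2$ from $x$. So $x\in\Lambda(ab)$ forces them to lie on opposite sides of $x$, and an edge of the path straddles $x$. The descent argument gives a $\lambda$-upcrossing with an end within $3\lambda$ of $x$. By (b) and (6), such tame points cost $O(T_+)=o(L)$. $\square$

**Lemma 3.** *Let $\emptyset\ne N\subset N'$ be finite, let $\mathcal T$ be a shortest tree containing $N'$, and put $\Delta={\rm St}(N')-{\rm St}(N)$. Let $0<\tau\le\sigma$. Call $x\in\mathcal T$ exceptional if $\mathcal T\cap B(x,\sigma)$ has no coordinate of tolerance $3\tau$. The exceptional set has length at most $C\sigma(|N|+\Delta/\tau)$.*

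**Proof.** The subtree $\mathcal T_0$ spanning $N$ consists of at most $2|N|$ arcs whose interiors contain no point of $N$ and no branch point of $\mathcal T_0$. Discard $\mathcal T\setminus\mathcal T_0$, which has length at most $\Delta$. Discard the first and last $3\sigma$ of each arc. For any other $x$, let $I_x$ be the subarc of length $6\sigma$ centered at $x$. Let $I_x^+$ be $I_x$ with the components of $\mathcal T\setminus\mathcal T_0$ attached to it.

Discard $x$ if one of these components has length at least $\tau$. There are at most $\Delta/\tau$ such components. Discard $x$ also if $I_x$ has excess at least $\tau$. At most $\Delta/\tau$ such arcs can be disjoint, since they could be replaced by segments. So far we have discarded length at most $C\sigma(|N|+\Delta/\tau)$. For the remaining $x$, position along $I_x$ gives a coordinate of tolerance $3\tau$ on $I_x^+$.

A remaining exceptional $x$ therefore has a point $y(x)\in\mathcal T\setminus I_x^+$ within distance $\sigma$. Take a maximal family of such $x$ with disjoint $I_x$, and let $m$ be its size. Join $x$ to $x'$ when $y(x)\in I_{x'}^+$. This graph has out-degree at most one, so it has an independent set of size at least $m/3$.

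For each member of that set in turn, add the segment from $x$ to $y(x)$. Delete the half of $I_x$ that lies on the resulting cycle, with its attachments. The tree still connects $N$ and is shorter by at least $2\sigma$. Hence $m\sigma\le C\Delta$, and the remaining exceptional set has length at most $12m\sigma$. $\square$

**Proof of Theorem 3.** Let $K\to\infty$ be any sequence of integers with $K\le K_0$, and put $m=K^{10}$. We shall use the freedom to let $K$ grow slowly. The definitions of runs and successors do not depend on $K$.

Divide the lengths above roughly $n^{-2}$ into *windows* $(\lambda_{j-m},\lambda_j]$, with $j$ in one residue class modulo $m$. For each window take a maximal $h$-separated set $Z\subset\Gamma$. We use either the *coarse* nets, with $h=2^{-2m}\lambda_j$, or the *fine* nets, with $h=2^{2m}\lambda_j/L$. Steps 1–5 apply to both. Put $r=h/K^9$. For an edge $g$ in the window, put
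$$V(g)=\min_{z\in Z}X_g(z),\qquad v(g)=\min\{V(g),\,K^6|g|/L\}.$$
Below the lowest window put $v=0$. A *follower* of $x$ is a later point $y$ with $d(x,y)\le r$ and $c(y)\ge(1-1/K)c(x)$.

*Step 1: typical splits.* Call $e$ *typical* if the following hold.

1. It is $K$-regular, and $|e|$ differs from both ends of its window by a factor at least $2^{K^5}$.
2. The point $x$ is $(K^2\delta L,K^3\delta)$-straight and $(\delta L/K^2,\delta/K)$-straight. We combine the two coordinates into one function $\pi$, of tolerance $CK^3\delta$ on the large ball and $\delta/K$ on the small one.
3. The splits on any descending line from $e$ cost at most $K^4\delta$.
4. Each $z\in Z\cap B(x,K^2\delta L/2)$ has $d(x,z)>10r$, and for all $y\in\Gamma\cap B(x,2r)$,
$$|d(y,z)-d(x,z)+\pi(y)\,{\rm sign}\,\pi(z)|\le\delta/\sqrt K.\tag{7}$$
5. The point $x$ has a follower.

We show that $e$ is typical whp. Properties 1 and 2 follow from Theorem 2 and a suitable choice of the residue class.

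For property 3, go down the forest. At each $K$-regular violator that is not on a line already chosen, choose a minimal violating line. These lines are disjoint. A $K$-regular split of cost $c'$ shortens the current edge by at least $c'L/(3K)$, and no split lengthens it by more than its cost. So the $K$-regular splits on a chosen line cost at most $7K^2\delta$, while the whole line costs more than $K^4\delta$. The violators therefore cost at most $7T/K^2$.

For property 4, fix a level and a window. Cover the relevant points by $O(K^2/(\delta L))$ balls of radius $\delta L/(4K^2)$ centered at such points. In each ball use the coordinate of the center. There are $O(K^2\delta L/h)$ relevant points $z$. For each of them, the function
$$y\mapsto d(y,z)-|\pi(y)-\pi(z)|$$
is $O(K^3\delta)$. On the small ball it is nondecreasing, up to $\delta/K$, as $y$ moves towards $z$. So it oscillates by more than $\delta/(2\sqrt K)$ on only $O(K^4)$ disjoint coordinate intervals. The points that fail for this $z$ thus lie in $O(K^4)$ intervals of length $O(r)$, and cost $O(K^4r)$. The total is $O(1/K)$ per level.

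For property 5, divide each level into $O(K)$ cost classes and $\Gamma$ into $O(1/r)$ cells of diameter $r$. Only the last point of a class in a cell can fail. This costs $O(K\delta/r)=o(1)$ per level.

*Step 2: the greedy condition.* Let $e$ be typical and let $y$ be a follower, say with $\pi(y)>0$. Start at the child of $e$ that straddles $y$. Follow straddling children until reaching an edge $f=ab$ of the tour into which $y$ is inserted. Call this the *follower line* of $y$. By property 3, it stays in the large ball.

By (1), $X_f(y)\ge c(y)$, so $f$ does not lie in the small ball. Hence all edges of the line have length at least $\delta L/(3K^2)$, and they lie in the window of $e$. Let $\pi(a)\le\pi(y)$. By (2) and property 3, $\pi(a)\ge-CK^4\delta$, so $a\in B(x,2r)$.

For $z$ as in property 4 with $\pi(z)>0$, (7) gives
$$X_f(z)\ge X_f(y)-\big(d(a,y)+d(y,z)-d(a,z)\big)\ge c(y)-C\delta/\sqrt K.$$
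For all other $z\in Z$, $X_f(z)$ is much larger than $c$. Hence
$$v(f)\ge c^-(e):=(1-C/\sqrt K)\,c(e).\tag{8}$$

*Step 3: a potential.* Let $u(g)$ be the maximum of $v(g)$ and the numbers $c^-(e)$, over typical $e$ having a follower line through $g$. Then $u(g)\le K^6|g|/L$. Put
$$\epsilon(e)=\big(u(e)-u(e_1)-u(e_2)\big)_+.$$
We claim that $\sum\epsilon(e)=o(L)$.

If $u(e)>v(e)$, then by (8) the relevant follower line continues to a child, and $\epsilon(e)=0$. Suppose $u(e)=v(e)$.

If $e$ is typical, each child straddles a point of $Z$, so $v(e_i)=V(e_i)\le CK^3\delta$. By (2),
$$v(e)\le c+\min_iv(e_i).\tag{9}$$
One child has $u\ge c^-(e)$, so $\epsilon(e)\le Cc/\sqrt K$.

For any other $e$, (2) gives $\epsilon(e)\le c(e)$, plus $K^6\min(|e_i|,|e|)/L$ for each child outside the window of $e$. The children that cross a threshold $\lambda$ downwards have total length at most $T+\lambda U(\lambda)$. To see this, follow their descendants to final edges or upcrossings, using the subadditivity of $\min(|\cdot|,\lambda)$. There are $O(L/m)$ windows, so by (6) the extra terms total $O(K^6L/m)$. This proves the claim.

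Now put
$$\psi(u,\ell)=\frac{u^2}{u+\ell},\qquad\Psi(g)=\psi\big(u(g),|g|/L\big).$$
The function $\psi$ is increasing in $u$, decreasing in $\ell$, and 1-Lipschitz in each. Moreover,
$$\psi(u_1,\ell_1)+\psi(u_2,\ell_2)-\psi(u_1+u_2,\ell_1+\ell_2)=\frac{(u_1\ell_2-u_2\ell_1)^2}{(u_1+\ell_1)(u_2+\ell_2)(u_1+u_2+\ell_1+\ell_2)}.\tag{10}$$
So $\Psi(e_1)+\Psi(e_2)-\Psi(e)\ge-\epsilon(e)-c(e)/L$. These differences telescope to at most $K^6T/L$. It follows that
$$\sum_e|\Psi(e_1)+\Psi(e_2)-\Psi(e)|=o(L).\tag{11}$$

*Step 4: one split.* Write $\approx$ for equality up to $o_p(c)$. By (11) and (R1), $\Psi(e)\approx\Psi(e_1)+\Psi(e_2)$. We also have $|e_i|/L\asymp_pc$ and $\max_iu(e_i)\ge c^-$. Hence $u(e)\approx u(e_1)+u(e_2)$, and the right side of (10) is $o_p(c)$.

If $u(e)\le u(e_i)$ for some $i$, then $\Psi(e_i)$ would exceed $\Psi(e)$ by an amount of order $c$. So whp $u(e)=v(e)$. Then (9) gives $\max_iu(e_i)\approx c$, and (10) shows that the $u(e_i)$ are proportional to the lengths. Using (9) once more, we obtain
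$$u(e)=v(e)=V(e)\approx\theta|e|,\qquad u(e_i)\approx\theta|e_i|,\qquad V(e_i)\ge\theta\min(|e_1|,|e_2|)-o_p(c).\tag{12}$$

*Step 5: part (a).* Let $g_0=e_i,g_1,\dots,g_t$ be the run. Different runs are disjoint. By (R1), the minor costs on this run and its terms in (11) sum to $o_p(c)$.

Consider $j$ with $|g_j|\ge|g_0|/3$. By (2) and (12), both $v(g_j)$ and $\Psi(g_j)$ are at least of order $c$. Also
$$\Psi(g_j)+\sum\Psi(g')\approx\Psi(g_0),\tag{13}$$
where the sum is over the tail edges produced so far. In particular, no such $g'$ has $u(g')\ge u(g_0)-o_p(c)$.

It follows that $u(g_j)\ge u(g_0)-o_p(c)$. If $u(g_0)=v(g_0)$, this is (2). Otherwise the follower line that defines $u(g_0)$ cannot enter a tail. So it contains $g_j$, or it ends earlier on the run, in which case (8) and (2) apply.

Now (13) forces $|g_j|=(1+o_p(1))|g_0|$ and $u(g_j)\approx u(g_0)$, uniformly in $j$. One step at most halves the length, so by induction this holds along the whole run. Whp $g_t$ is not final, by (R1), since $\sum_{\rm final}|g|/L=O(1)$. Thus $g_t=e_i^*$.

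To compare costs, take $K=K_0$. Both children of $g_t$ then lie in the same window and have $K^6|\cdot|/L\gg c$. Suppose $c(g_t)=o(c)$ with probability bounded away from zero. On that event both children have $u$ at least of order $c$, and one has $u\ge u(g_t)-o(c)$. This contradicts the smallness of the term of $g_t$ in (11).

So $c=O_p(c(e_i^*))$. By (R2), (12) applies to $e_i^*$ as well. Comparing the two expressions for $u(e_i^*)$ proves (a).

*Step 6: part (b).* Fix $Q$ and $\varepsilon$. Suppose a $Q$-regular $e$ has a member of generation $j$ longer than $\varepsilon|e|$. Whp the $j$ successors leading to it each cost at least $\varepsilon c(e)/C$. Lengths shrink by a fixed factor at each $Q$-regular split, so a given split is used in this way by $O_{Q,\varepsilon}(1)$ ancestors. Such $e$ therefore cost $O_{Q,\varepsilon}(L/j)+o(L)$. This proves the first claim.

Different splits have disjoint $j$th generations. By (a) and the first claim, the inner members descending from $G$ carry all but a vanishing fraction of $\sum w$. This proves the second claim.

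*Step 7: tails are short.* A tail is a subpath of the path produced by its run, so its excess is $o_p(c)$. By (a), $W_j$ lies within $o_p(|e|)$ of $x$. By Theorem 2(a), it therefore lies in a straight ball with tolerance $o_p(c)$.

Use the fine nets. If $|W_j|>10h$, some edge of $W_j$ straddles a point of $Z$. By (2), the first edge of the run then has $V=o_p(c)$, contrary to (12). So whp $|W_j|\le10h\le2^{4m}c$. Since $K$ may grow arbitrarily slowly, $|W_j|=O_p(c)$.

*Step 8: consequences of a backward tail.* As its excess is $o_p(c)$, the tail $W_j$ points either forward or backward. Suppose that, with probability bounded away from zero along a subsequence, it points backward and its length is at least a fixed multiple of the cost.

We change notation. Let $q$ be the point whose chain we follow. Let $e$ be the split whose child $g_0$ starts the run of $W_j$, and let $e^*$ be the end of that run. The symbols $x,c,\delta,\theta$ now refer to $e$. Thus $x=q$ when $j=1$, and $q$ determines $e$ once the side is fixed.

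Use the coarse nets, and take $z\in Z$ minimizing $X_{e^*}$. Let $f$ be an edge of the run, and let $b_f$ be the length of the part of $W_j$ created after $f$. Up to $o_p(c)$, the length of $f$ is that of $e^*$ plus the remaining parts of both tails. By (7) at $q$, the end of $f$ near $q$ is closer to $z$, by $b_f$, than the corresponding end of $e^*$. Hence
$$V(f)\le X_f(z)\le V(e^*)-2b_f+o_p(c)=\theta|g_0|-2b_f+o_p(c).\tag{14}$$

Take $f=g_0$ and compare with (12). We find that $g_0$ is the longer child, and that the other child has $u\le c-2|W_j|+o_p(c)$. So every follower line starts at $g_0$. It cannot enter a tail, by (13). It cannot pass beyond $e^*$, by (12) for $e^*$. So it ends on the run, at an edge $f$ with $b_f=o_p(c)$, by (8) and (14).

Let $W^\circ$ be the shortest initial subpath of $W_j$ with at least half its length. We have shown that every follower $y$ satisfies:

* **(F1)** $y$ lies on the side of $x$ towards $g_0$.
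* **(F2)** All edges of $W^\circ$ were created before $y$ was inserted.
* **(F3)** $X_{e^*}(y)\ge\delta/2$.

Here (F3) follows from (1) and (2). Since $K$ may grow arbitrarily slowly, a diagonal argument gives a constant $\rho>0$ for which (F1)–(F3) hold, outside an event of small probability, for all later $y$ with $d(x,y)\le\rho\delta L$ and $c(y)\ge(1-\rho)c$.

Choose a large constant $Q$, and then decrease $\rho$ so that it is much smaller than $1/Q$. We obtain a family $\mathcal H$ of such splits, of cost $\Omega(L)$, with these properties:

* The splits of $x$ and $q$ are $Q$-regular and satisfy Theorem 2(d) with parameter $1/Q$, and $c/2\le c(q)\le Qc$.
* The point $x$ is $(\sigma,Q\delta)$-straight with $\sigma\ge3|e|$. Both $x$ and $q$ are $(10\rho\delta L,\delta/(1000Q))$-straight.
* We have $|W_j|\ge\delta/Q$. The tails $W_1,\dots,W_j$ at $q$ and the first tail at $x$ have total length at most $Q\delta$.

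**Claim.** *For every $\alpha>0$ there is $\beta>0$ such that, outside a part of $\mathcal H$ of arbitrarily small prescribed relative cost, the following holds. Some edge of length at most $\alpha\delta L$, created before $W^\circ$ is complete, has $B(q,\beta\delta L)$ in its lens.*

The lens of the ends of $W^\circ$ contains a ball of radius $\delta/(10Q)$ centered on $\Gamma$. Call it the *hole* of $e$. Take large constants $k'\ll k''$. Consider those $e$ whose holes contain no point $q'=q(e')$ with $e'\in\mathcal H$ between $k'$ and $k''$ levels lower.

Within $k''$ consecutive levels, their concentric holes of half the radius overlap at most $CQk'$ times. Each has measure at least $\delta/(20Q)$. So these splits cost $O(Q^2k'L/k'')$, and we discard them.

For any other $e$, Theorem 2(d) at $q'$ shows that $q'$ was inserted before $W^\circ$ was complete. The edge split by $q'$ has length at most $4Q^22^{-k'}\delta L$. Its lens contains $B(q,2^{-k''}\delta L/(5Q))$. This proves the claim.

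*Step 9: the case $j=1$.* Here $q=x$. Apply the claim with $\alpha=1/Q$. As in the proof of property 5, almost every $e\in\mathcal H$ has a later member of $\mathcal H$, of the same level and nearly the same cost, whose point $y$ is within $\min(\beta,\rho)\delta L$ of $x$. By (F2) and the claim, $y$ violates Theorem 2(d). So $W_1$ points forward.

*Step 10: the case $j\ge2$.* Now $q$ is near the end of $g_0$ opposite to $x$. Classify the members of $\mathcal H$ by level, by cost up to a factor $1-\rho$, and by balls of diameter $\rho\delta L$ containing $x$ and $q$.

Every subfamily with at least half the cost has a class of at least $\eta_1L$ members, where $\eta_1>0$ is fixed. Within a class, (F1)–(F3) apply to each pair, and no member descends from another. The points $q$ are $\delta/4$-separated, as are the points $x$.

Orient coordinates from the $q$'s to the $x$'s. By (F1), the $x$'s decrease with time. Put $J=100Q$, and cut the class, in time order, into $2J$ groups of nearly equal size.

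Suppose that, for every two consecutive groups, the upper quartile of the $q$'s in the earlier one is at most the lower quartile in the later one. Choose the median member of every second group, and write their successors $e^*$ as $a_ib_i$, $1\le i\le J$. The $a_i$ increase and the $b_i$ decrease, in steps of order $\delta L$.

Apply (F3) for member $i$ to the point of member $i+1$. By Step 9, that point lies between $b_{i+1}$ and $b_i$, up to $o(\delta)$. The triangle inequality gives
$$d(a_i,b_i)+\delta/3\le d(a_i,a_{i+1})+d(a_{i+1},b_{i+1})+d(b_{i+1},b_i).$$
Sum over $i$, using the two coordinates of small tolerance. The path $a_1a_Jb_Jb_1$ then has excess at least $(J-1)\delta/4$. But its points are in order in a coordinate of tolerance $Q\delta$, so its excess is at most $4Q\delta$. This is impossible.

Hence the class contains subfamilies $\mathcal A$ and $\mathcal B$, each with at least $\eta_2L$ members, such that:

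* all of $\mathcal A$ precedes all of $\mathcal B$ in time;
* the $q$'s of $\mathcal A$ exceed those of $\mathcal B$ by at least $\eta_2\delta L$.

Here $\eta_2>0$ depends only on $\eta_1$ and $Q$. Let $\pi$ be the large coordinate of one member, and let $Y$ be the set of values $\pi(q)$ from $\mathcal A$. For each member of $\mathcal B$, the edge $e^*$ spans $Y$. We show that its descendants have too little room to pay their costs near $Y$.

Before selecting the class, fix a large $I$ and a small $\varepsilon_1$, and make the following choices for $i=1,\dots,I$.

* By (b), choose a large $k_i$ such that generations $k_i,\dots,2k_i$ of $e^*$ have lengths at most $\varepsilon_i\delta L/4$.
* By Theorem 2(d) and (R2), choose $\alpha_i$ such that their points lie in no lens of an earlier edge of length at most $\alpha_i\delta L$.
* Take $\beta_i$ from the claim, and put $\varepsilon_{i+1}=\min(\beta_i,\varepsilon_i)/8$.

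We also require these generations to be tame and to satisfy (a). The choices can be made so that all exceptions together have less than half the cost of $\mathcal H$. We select the class from the rest, so $\eta_1$ and $\eta_2$ do not depend on $I$.

The $\delta$-neighborhood of $Y$ has measure at least $\eta_2\delta L/(CQ)$. Fix a member of $\mathcal B$ and a generation between $k_i$ and $2k_i$. Its edges cover this neighborhood, up to measure $o(\delta L)$. Those shorter than $64^{-k_i}\delta L$ have total length at most $16^{-k_i}\delta L$. Since $\theta\ge1/(QL)$, the other edges meeting the neighborhood cost at least $\eta_2\delta/(CQ^2)$.

Summing over $\mathcal B$ and these generations gives cost at least $k_i\eta_2^2\delta L/(CQ^2)$. It is spread over at most $6k_i+O(\log Q)$ levels.

The points of these splits have coordinates within $\varepsilon_i\delta L/2$ of $Y$. By (F2), they are inserted after the edges that the claim provides for $\mathcal A$. So their coordinates are at least $4\varepsilon_{i+1}\delta L$ from $Y$. Put
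$$S_i=\{t\in\mathbb R:\ \varepsilon_{i+1}\delta L<{\rm dist}(t,Y)\le\varepsilon_i\delta L\}.$$
The interval of radius $\varepsilon_{i+1}\delta L$ about each such coordinate lies in $S_i$. By Theorem 2(b), these splits therefore cost at most $C|S_i|$ per level.

It follows that $|S_i|\ge\eta_3\delta L$, where $\eta_3>0$ is independent of $i$ and $I$. But the $S_i$ are disjoint and lie in an interval of length $\delta L$. Taking $I>1/\eta_3$ gives a contradiction. So $W_j$ points forward, and (c) is proved. $\square$
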